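\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\CMn}{\mathbb{CM}_n}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\op}{o_{\mathrm p}}
\newcommand{\Op}{O_{\mathrm p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

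\title{Largest components of random graphs with given degree sequence\\ at all sublinear scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the largest components of a uniformly random simple graph with prescribed degrees when there is no giant component. No regularity, moment or maximum degree condition is imposed. We give an explicit function of the degree sequence that determines the number of vertices in the largest component up to a factor bounded in probability, uniformly over all graphical sequences. Above the critical window we prove a law of large numbers. It covers every sequence with infinite variance and no giant component, including a range left open by Coulson and Perarnau, and its centring can differ from that of the configuration model. We also show that the second largest component has $O(n^{2/3})$ vertices in probability, unless almost all degrees are equal to $2$.
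\end{abstract}

\section{Introduction}\label{sec:intro}

Throughout, $\bfd_n=(d_1,\dots,d_n)$ is a degree sequence on the vertex set $[n]$, with $1\le d_1\le\dots\le d_n=\Delta$ and with even sum $m$. We write $n_k$ for the number of vertices of degree $k$, and $d(S)\coloneqq\sum_{v\in S}d_v$.

Two random graphs are attached to $\bfd_n$. The \emph{uniform model} $\Gn$ is a uniformly random simple graph with these degrees; whenever it appears, $\bfd_n$ is understood to be graphical. The \emph{configuration model} $\CMn$ is the multigraph given by a uniformly random pairing of $m$ half-edges, $d_v$ of which belong to $v$. We denote by $L_1(G)\ge L_2(G)$ the numbers of vertices in the two largest components of $G$, with $L_2(G)=0$ if $G$ is connected. Limits are taken as $n\to\infty$, possibly along a subsequence. The abbreviation \emph{whp} means with probability $1-o(1)$, and $\op$ and $\Op$ refer to convergence and boundedness in probability.

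Joos, Perarnau, Rautenbach and Reed~\cite{JPRR} characterised the sequences for which $\Gn$ has a giant component, that is, one with a linear number of vertices. When there is none, their theorem says only that $L_1(\Gn)=\op(n)$, and the truth may be anywhere between a constant and almost $n$. The aim of this paper is to find the right scale for every degree sequence.

Define
\begin{equation}\label{eq:QRb}
Q\coloneqq\frac1m\sum_{v}d_v(d_v-2),\qquad R\coloneqq\frac1m\sum_{v}d_v(d_v-2)^2,\qquad b\coloneqq(Rm)^{1/3}.
\end{equation}
Note that $\Delta\le b+2$. For $s\in[0,1]$ let $\beta_d(s)\coloneqq1-(1-s)^d$, and put
\begin{equation}\label{eq:F}
F(s)\coloneqq\sum_v(d_v-2)\beta_{d_v}(s),\qquad \rho\coloneqq\max\{s\in[0,1]:F(s)\ge0\}.
\end{equation}
The function $F$ is concave, with $F(0)=0$, $F'(0)=Qm$ and $F(1)=m-2n$. The number $\rho$ plays the role of a survival probability: it is positive if $Q>0$ and zero if $Q<0$. Moreover, $\rho<1$ if and only if $m<2n$.

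If $Q<0$, let $\varphi(t)\coloneqq m^{-1}\sum_vd_ve^{t(d_v-2)}$, let $\theta_0\in(0,\infty]$ be the point at which $\varphi$ is smallest, and set
\begin{equation}\label{eq:T}
T\coloneqq1+\frac{\log\bigl(2+|Q|m\min\{\theta_0,1\}^2\bigr)}{\log(1/\varphi(\theta_0))}.
\end{equation}
Here $\theta_0=\infty$ exactly when $\Delta\le2$, and $T=1$ if $\varphi(\theta_0)=0$. Finally, define
\begin{equation}\label{eq:Lambda}
\Lambda=\Lambda(\bfd_n)\coloneqq
\begin{cases}
\rho n+\dfrac{n}{1+b}&\text{if }Qm\ge-b^2,\\[2mm]
T&\text{if }Qm<-b^2.
\end{cases}
\end{equation}

Our first result says that $\Lambda$ is always the scale of the largest component.

\begin{theorem}\label{thm:order}
For every $\delta>0$ there exists $C>0$ such that, for every $n$ and every graphical degree sequence $\bfd_n$,
\[
\bP\bigl(\Lambda/C\le L_1(\Gn)\le C\Lambda\bigr)\ge1-\delta.
\]
\end{theorem}

\begin{remark}[The critical window]\label{rem:window}
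We call a sequence \emph{subcritical} if $Qm/b^2\to-\infty$, \emph{critical} if $Qm\ge-O(b^2)$ and $\rho b=O(1)$, and \emph{supercritical} if $\rho b\to\infty$. The quantities $b^2/m=m^{-1/3}R^{2/3}$ and $m/b=m^{2/3}R^{-1/3}$ are the window width and the critical scale found by Hatami and Molloy~\cite{HM} under a condition on $\Delta$. In general the upper end of the window cannot be read from $Q$ and $R$. For example, add one vertex of degree $\Delta$, where $n^{1/3}\ll\Delta\ll n$, to a sequence with degrees $1$ and $3$ and $Q=0$. Then $Qm\sim b^2$, but $\Lambda\asymp\sqrt{\Delta n}\gg n/b$.
\end{remark}

Between the window and the linear scale we obtain the asymptotic value of $L_1$. For this, $F$ has to be corrected for the fact that a vertex can be joined only once to a given vertex of very large degree. Let $U\coloneqq\{u:d_u>\sqrt m\}$ and define
\begin{equation}\label{eq:Fstar}
F_*(s)\coloneqq d(U)+\sum_{v\notin U}(d_v-2)\Bigl(1-(1-s)^{d_v}\prod_{u\in U}\frac{m}{m+d_ud_v}\Bigr).
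\end{equation}
This function is concave and $F_*(0)\ge0$ (see Lemma~\ref{lem:Fstar}). Put
\[
s_*\coloneqq\max\{s\in[0,1]:F_*(s)\ge0\},\qquad\rho_*\coloneqq s_*+d(U)/m.
\]

\begin{theorem}\label{thm:LLN}
Let $\bfd_n$ be any graphical degree sequence with $\rho\to0$ and $\rho b\to\infty$. Then
\[
L_1(\Gn)=(1+\op(1))\rho_*m\qquad\text{and}\qquad L_2(\Gn)=\op(\rho_*m).
\]
Moreover, $c\rho\le\rho_*\le(1+o(1))\rho$ for an absolute constant $c>0$ and all large $n$.
\end{theorem}

The usual way to prove a statement about $\Gn$ is to prove it for $\CMn$ and appeal to the next result.

\begin{theorem}[Janson~\cite{J09}]\label{thm:simple}
If $m\to\infty$ and $\sum_vd_v^2=O(m)$, then $\liminf\bP(\CMn\text{ is simple})>0$. Conditionally on being simple, $\CMn$ is distributed as $\Gn$.
\end{theorem}

\begin{remark}[Infinite degree variance]
Suppose that $\rho\to0$. By Lemma~\ref{lem:drift}, the condition $\rho b\to\infty$ holds whenever $Qm/b^2\to\infty$, and also whenever $\sum_vd_v^2/m\to\infty$. So Theorem~\ref{thm:LLN} covers all the sequences without a giant component for which the probability of being simple tends to zero.
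\end{remark}

The formula becomes very simple when a set of hubs is added to a sequence of small degrees.

\begin{corollary}\label{cor:field}
Let $S_0\subset[n]$ be nonempty and put
\[
m_0\coloneqq d(S_0),\qquad Q_0\coloneqq\frac1m\sum_{v\notin S_0}d_v(d_v-2),\qquad R_0\coloneqq\frac1m\sum_{v\notin S_0}d_v(d_v-1)(d_v-2).
\]
Suppose that the equation $m_0/m+Q_0\sigma-R_0\sigma^2/2=0$ has a positive root $\sigma$, and that $\sigma\max_{v\notin S_0}d_v\to0$ and $\sigma\min_{v\in S_0}d_v\to\infty$. Then $L_1(\Gn)=(1+\op(1))\sigma m$.
\end{corollary}

\begin{remark}
If $Q_0<0$ and $Q_0^2m\gg R_0m_0$, then $\sigma m\sim m_0/|Q_0|$. This has the form of the upper bound of Coulson and Perarnau~\cite{CP}, who asked what happens when $Q_0^2n=O(m_0)$. The corollary describes the crossover in that range: $\sigma m\sim\sqrt{2m_0m/R_0}$ if $Q_0^2m\ll R_0m_0$, and $\sigma m\sim2Q_0m/R_0$ if $Q_0>0$ and $Q_0^2m\gg R_0m_0$. Theorems~\ref{thm:order} and~\ref{thm:LLN} answer the question without any separation between the hubs and the other vertices.
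\end{remark}

The correction in~\eqref{eq:Fstar} cannot be dropped. The two models can disagree even when the hubs carry a vanishing fraction of the edges.

\begin{proposition}\label{prop:example}
There are degree sequences with $m\sim n$ and $\Delta\sim n^{3/4}$ for which, in probability,
\[
\frac{L_1(\Gn)}{n^{3/4}}\to1+x=1.768\ldots\qquad\text{and}\qquad\frac{L_1(\CMn)}{n^{3/4}}\to y=1.841\ldots,
\]
where $x$ and $y$ are the positive solutions of $x=1-e^{-x}/2$ and $y=2-e^{-y}$.
\end{proposition}

Our last result bounds the second largest component in all regimes at once.

\begin{theorem}\label{thm:second}
There is an absolute constant $C$ such that, for every graphical degree sequence with $n_1\ge1$ and every $x>0$,
\[
\bP\bigl(L_2(\Gn)\ge x\,n/n_1^{1/3}\bigr)\le C/x.
\]
\end{theorem}

\begin{remark}
Suppose that $n_2/n$ is bounded away from $1$. If $m<2n$, then $n_1\ge(n-n_2)/2$ and the theorem gives $L_2(\Gn)=\Op(n^{2/3})$. If $m\ge2n$, there is a giant component (see Section~\ref{sec:prooforder}) and $L_2(\Gn)=\Op(n^{1/3})$ by~\cite[Theorem~1.1]{ARYap}. Hence $L_2(\Gn)=\Op(n^{2/3})$ for all such sequences, and this is attained by critical sequences of bounded degree~\cite{Riordan}.
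\end{remark}

\subsection{Previous work}\label{sec:prev}

Molloy and Reed~\cite{MR95,MR98} showed that, for sufficiently regular sequences, the sign of $Q$ decides whether there is a giant component, and they computed its size. Their hypotheses were weakened by Janson and Luczak~\cite{JL} and by Bollob\'as and Riordan~\cite{BR}. The criterion of~\cite{JPRR} needs no regularity at all. Its authors proposed extending to arbitrary sequences the known results on the subcritical regime and on the second largest component. Addario-Berry, Reed and Yap~\cite{ARYap} recently bounded $L_2$ for arbitrary sequences that have a giant component.

Below the linear scale, sharp results for $\Gn$ have relied on Theorem~\ref{thm:simple}, and so on a bounded second moment. Pittel~\cite{Pittel} and Janson~\cite{J08} treated subcritical sequences with power-law tails. Riordan~\cite{Riordan} described the whole transition for bounded degrees. Hatami and Molloy~\cite{HM} found the critical window when $\Delta$ is at most about $b/\log n$, and observed that some such condition is needed for their bounds. Scaling limits in the window appear in~\cite{DHLS17,DHLS20}. Van der Hofstad, Janson and Luczak~\cite{HJL} proved a law of large numbers when $Q\to0$, $Qm/b^2\to\infty$ and the degree distribution has a nondegenerate limit. This is a special case of Theorem~\ref{thm:LLN}, in which $\rho_*\sim\rho$ by Lemma~\ref{lem:Fstar}.

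Our starting point is the paper of Coulson and Perarnau~\cite{CP}. For $Q<0$ they bounded $L_1$ from above in terms of $\varphi(\theta_0)$, under assumptions that include a fourth moment condition, and~\eqref{eq:T} is a variant of their bound. For the uniform model with no moment condition they proved an upper bound $O(m_0/|Q_0|)$, provided that $Q_0<0$, $Q_0^2n\gg m_0$ and $m_0$ is large enough. We know of no earlier result that gives matching bounds for general sequences with infinite variance and no giant component.

We borrow several ideas. The continuous-time exploration is a variant of the one in~\cite{JL,HJL}, and the use of the size-biased order of components goes back to Aldous~\cite{Aldous}. Exploring from the set of high degree vertices comes from~\cite{JPRR}. Lemma~\ref{lem:edge} is modelled on the edge probability estimates of Gao and Ohapkin~\cite{GO}, and Lemma~\ref{lem:fringe} uses a martingale argument of Nachmias and Peres~\cite{NP}. Switchings are used in~\cite{JPRR,ARYuan} to connect the vertices of degree at least $\sqrt m$ divided by a power of $\log m$. The main new tool is Theorem~\ref{thm:switch}, which is effective for much smaller degrees.

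In and below the window we determine only the scale of $L_1$, and not its limit law. When $\rho$ is bounded away from zero, the lower bound in Theorem~\ref{thm:order} is deduced from~\cite{JPRR}.

\section{A switching inequality}\label{sec:switch}

The next theorem holds for every graphical sequence. It says that the components containing a vertex of degree larger than $D$ form a single component, apart from $O(m/D)$ vertices on average.

\begin{theorem}\label{thm:switch}
For every integer $D\ge1$,
\[
\bE\sum_{\cC}\min\Bigl\{|\cC|,\frac{L_2(\Gn)^2}{|\cC|}\Bigr\}\le\frac{8m}{D},
\]
where the sum is over the components of $\Gn$ that meet $H\coloneqq\{u:d_u>D\}$.
\end{theorem}

\begin{proof}
We count switchings, giving a graph $G$ the weight $1/\chi(G)$, where $\chi(G)$ is the sum of $|\cC|^2$ over all components of $G$. Let $\cC(v)$ denote the component of $v$.

Fix vertices $r$ and $z$. Among the graphs with degree sequence $\bfd_n$, let $\cA$ consist of those in which $\cC(z)\ne\cC(r)$ and $\cC(z)$ meets $H$, and let $\cB$ consist of those in which $\cC(z)=\cC(r)$.

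For $G\in\cA$, let $u$ be the vertex of $H$ nearest to $z$, with ties broken by label. Fix a shortest path $P$ from $z$ to $u$, and a spanning tree of $\cC(r)$ rooted at $r$. Choose a neighbour $w$ of $u$ with $uw\notin P$. Choose $y\in\cC(r)\setminus\{r\}$ and let $x$ be its parent. There are at least $D(|\cC(r)|-1)\ge D|\cC(r)|/2$ choices for $(w,y)$. Let
\[
G'\coloneqq G-uw-xy+ux+wy.
\]
The new edges join different components of $G$, so $G'$ is simple, and it has the same degrees as $G$. The path $P$ and the tree path from $x$ to $r$ survive, so $G'\in\cB$. Also, $\chi(G')\le\chi(G)+2|\cC(z)||\cC(r)|\le2\chi(G)$.

We claim that $(G',w,y)$ determines $G$. In $G'-wy$, the edge $ux$ is the only one leaving the old vertex set of $\cC(z)$. So in this graph the distance from $z$ to $u$ is the same as in $G$, no vertex of that set is nearer to $z$ than it was in $G$, and every other vertex is farther from $z$ than $u$ is. Hence $u$ is still the vertex of $H$ nearest to $z$. Every path from $u$ to $r$ in $G'-wy$ begins with $ux$, which identifies $x$ and proves the claim.

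A graph has $m$ ordered pairs $(w,y)$ of adjacent vertices. Therefore
\[
\frac D2\sum_{G\in\cA}\frac{|\cC(r)|}{\chi(G)}\le2m\sum_{G'\in\cB}\frac1{\chi(G')}.
\]
Sum over all $(r,z)$. Each $G'$ lies in $\cB$ for exactly $\chi(G')$ pairs, so
\[
\bE\sum_{\cC:\,\cC\cap H\ne\emptyset}|\cC|\Bigl(1-\frac{|\cC|^2}{\chi(\Gn)}\Bigr)\le\frac{4m}D.
\]
Single out one largest component. For that component the bracket is at least $L_2^2/(L_1^2+L_2^2)\ge L_2^2/(2L_1^2)$, and for every other it is at least $1/2$. The theorem follows.
\end{proof}

\section{Sublinear regimes for the configuration model}\label{sec:CM}

\subsection{Exploration process}\label{sec:explo}

We explore a configuration model starting from a set $V_0$, which may be empty and may contain vertices of degree $0$. Initially the vertices of $V_0$ are \emph{discovered}. An unpaired half-edge at a discovered vertex is \emph{open}. Let $X_t$ be the number of open half-edges after $t$ steps, and $\cF_t$ the history. Step $t+1$ is as follows.
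\begin{itemize}
\item[a)] If $X_t=0$, select a uniformly random unpaired half-edge and discover its vertex $v$. This is a \emph{restart}, and $X_{t+1}=d_v$.
\item[b)] If $X_t>0$, take the first open half-edge in some fixed order, select another unpaired half-edge uniformly at random, and pair the two. If the selected half-edge was open, this is a \emph{back step} and $X_{t+1}=X_t-2$. Otherwise its vertex $v$ is discovered and $X_{t+1}=X_t+d_v-2$.
\end{itemize}
Given the final pairing, each restart selects a uniform half-edge from the components not yet met. So, if there are at most $m$ half-edges, a given component $\cC$ disjoint from $V_0$ satisfies
\begin{equation}\label{eq:miss}
\bP(\text{the first $j$ restarts miss $\cC$}\mid\text{the pairing})\le e^{-j|\cC|/m}.
\end{equation}

We also run the process in continuous time $s\in[0,1)$, letting each eligible half-edge be selected at rate $1/(1-s)$. An undiscovered vertex $v$ is then discovered at rate $d_v/(1-s)$, whatever the current state. Hence the discovery times $\xi_v$, $v\notin V_0$, are independent, and $\bP(\xi_v\le s)=\beta_{d_v}(s)$. Let $X(s)$ be the number of open half-edges at time $s$. Let $B(s)$ and $J(s)$ count the back steps and the restarts up to time $s$, and define
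\[
V(s)\coloneqq\sum_{v\notin V_0}\ind{\xi_v\le s},\qquad Y(s)\coloneqq\sum_{v\notin V_0}(d_v-2)\ind{\xi_v\le s},\qquad Z(s)\coloneqq X_0+Y(s)-2B(s).
\]
Then $X=Z+2J$. Since $X$ is nonnegative and vanishes just before a restart, there is no restart while $Z>0$, and
\begin{equation}\label{eq:restarts}
-Z(s)\le2J(s)\le2+\sup_{t\le s}\max\{0,-Z(t)\}.
\end{equation}
Suppose that $\sum_{v\notin V_0}d_v\sim m$, $\sum_{v\notin V_0}d_v^2=O(m)$, $s_0\to0$ and $s_0m\to\infty$. Then $\bE V(s)\sim sm$ for $0<s\le s_0$, and Chebyshev's inequality and monotonicity give
\begin{equation}\label{eq:V}
\sup_{s\le s_0}|V(s)-sm|=\op(s_0m).
\end{equation}
To control $Z$, write
\[
\bar Z(s)\coloneqq X_0+\sum_{v\notin V_0}(d_v-2)\beta_{d_v}(s),\qquad\tilde Y\coloneqq Y-\bE Y,\qquad b_0^3\coloneqq\sum_{v\notin V_0}d_v(d_v-2)^2.
\]
Thus $Z=\bar Z+\tilde Y-2B$ and $\bar Z''\le0\le\bar Z'''$. If $V_0=\emptyset$, then $\bar Z=F$ and $b_0=b$.

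\begin{lemma}\label{lem:fluct}
For $0\le s_1\le s_2<1$,
\begin{equation}\label{eq:maximal}
\bE\sup_{s_1\le s\le s_2}|\tilde Y(s)-\tilde Y(s_1)|^2\le16(s_2-s_1)b_0^3.
\end{equation}
If $s_0\le1/2$ and $z\coloneqq\max_{s\le s_0}\bar Z(s)$, then
\[
\bE B(s_0)\le2s_0\bigl(2+z+8(s_0b_0^3)^{1/2}\bigr),\qquad\bE\sup_{s\le s_0}|Z(s)-\bar Z(s)|\le20(s_0b_0^3)^{1/2}+4s_0(2+z).
\]
\end{lemma}

\begin{proof}
By symmetrisation, the left side of~\eqref{eq:maximal} is at most $4\,\bE\sup_{s\le s_2}|\sum_v\epsilon_v(d_v-2)\ind{s_1<\xi_v\le s}|^2$, where the $\epsilon_v$ are independent uniform signs. Given the $\xi_v$, this sum is a martingale in $s$. By Doob's inequality the expression is at most $16\sum_v(d_v-2)^2\bP(s_1<\xi_v\le s_2)$. The density of $\xi_v$ is at most $d_v$, which proves~\eqref{eq:maximal}.

By~\eqref{eq:restarts} and the concavity of $\bar Z$, for $s\le s_0$ we have
\[
X(s)\le2+X_0+\sup_{t\le s}(Y(s)-Y(t))\le2+z+2\sup_{t\le s_0}|\tilde Y(t)|.
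\]
Back steps occur at rate at most $2X(s)$. The two remaining bounds now follow from~\eqref{eq:maximal}.
\end{proof}

\subsection{Deterministic properties of the drift}

The concavity of $F$ is measured by the nondecreasing function
\begin{equation}\label{eq:K}
K(s)\coloneqq F(s)-sF'(s)=\sum_v(d_v-2)\,\bP(\mathrm{Bin}(d_v,s)\ge2)\asymp\sum_{v:\,d_v\ge3}d_v\min\{1,sd_v\}^2,
\end{equation}
where the implied constants are absolute. In particular $K(s/2)\asymp K(s)$. Since $x^2e^{-x}\le\min\{1,x\}^2$, we also have
\begin{equation}\label{eq:Kexp}
\sum_{v:\,d_v\ge3}d_v^3e^{-sd_v}=O(K(s)/s^2).
\end{equation}

\begin{lemma}\label{lem:drift}
Suppose that $\rho<1$, and let $s\in(0,1]$.
\begin{enumerate}[(i)]
\item $F(t)\le(t/s)F(s)+(1-t/s)K(s)$ for all $t\in[0,1]$.
\item $\sum_vd_v\min\{1,\rho d_v\}\le7\rho m$ and $\sum_vd_v^2\le7m\max\{1,\rho\Delta\}$.
\item $|F'(s)-Qm|\le2b^3s$ and $Qm\le\rho b^3$.
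\item $n_1s\le|F(s)|+O(K(s)/s)$.
\item If $b\to\infty$ and $Qm\ge-O(b^2)$, then $K(1/b)\ge cb$ for large $n$, where $c>0$ is absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) says that $F$ lies below its tangent at $s$.

For (ii), if $\rho=0$ then $Q\le0$ and $\sum_vd_v^2\le2m$. Otherwise $F(\rho)=0$ gives
\[
n_1\rho=\sum_{d_v\ge3}(d_v-2)\beta_{d_v}(\rho)\ge\frac16\sum_{d_v\ge3}d_v\min\{1,\rho d_v\}.
\]
Adding the vertices of degree $1$ and $2$ gives the first bound. The second follows because $\rho d_v\le\max\{1,\rho\Delta\}\min\{1,\rho d_v\}$.

For (iii), $|F''|\le\sum_vd_v(d_v-1)(d_v-2)\le2b^3$. Hence $0>F(s)\ge Qms-b^3s^2$ for all $s\in(\rho,1]$.

For (iv), write $n_1s=-F(s)+\sum_{d_v\ge3}(d_v-2)\beta_{d_v}(s)$ and use $\beta_d(s)\le\min\{1,sd\}^2/s$.

For (v), we have $b^3\le n_1+\sum_{d_v\ge3}d_v^3$ and $n_1=\sum_{d_v\ge3}d_v(d_v-2)-Qm$. So $\sum_{d_v\ge3}d_v^3\ge b^3/3$ for large $n$. Now use~\eqref{eq:K} and $\Delta\le b+2$.
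\end{proof}

The sign of the third derivative makes the zeros of our drift functions stable under perturbation.

\begin{lemma}\label{lem:convex}
Let $0<\rho\le1/5$ and $K>0$ be any numbers. Let $f$ be a polynomial with $f(0)\ge0$, $f(3\rho)\le-K$ and $f''\le0\le f'''$ on $[0,1]$, and let $\sigma\coloneqq\max\{s\in[0,1]:f(s)\ge0\}$. Then $\sigma<3\rho$, $f(\sigma)=0$, $f\ge0$ on $[0,\sigma]$, and $f$ decreases on $[\sigma,1]$. For $0<\delta\le1$,
\begin{align*}
f(s)&\ge\delta^2K/9&&\text{if }\delta\rho\le s\le\sigma-\delta\rho,\\
f(s+\delta\rho)&\le f(s)-\delta^2K/9&&\text{if }\sigma\le s\le1-\delta\rho.
\end{align*}
\end{lemma}

\begin{proof}
The first assertions follow from concavity. The function $g(s)\coloneqq f(s)/s=f(0)/s+\int_0^1f'(us)\,du$ is convex on $(0,1]$, and $g(3\rho)\le-K/(3\rho)$. If $\sigma>0$ then $g(\sigma)=0$, and if $\sigma=0$ then $g(0+)=f'(0)\le0$. Comparing $g$ with its chord over $[\sigma,3\rho]$ gives
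\[
f(s)\ge\frac{Ks(\sigma-s)}{9\rho^2}\ \text{ on }[0,\sigma],\qquad f(s)\le-\frac{Ks(s-\sigma)}{9\rho^2}\ \text{ on }[\sigma,3\rho].
\]
This proves the first bound. It also gives $f(\sigma+\delta\rho)\le-\delta^2K/9$, which is immediate if $\sigma+\delta\rho>3\rho$. The second bound follows by concavity.
\end{proof}

\subsection{Exploring from a set}

In the next proposition $\rho$, $K$ and $m$ are arbitrary positive sequences. We will apply it to what remains of $\Gn$ after the edges at the hubs have been exposed. Let $N_0$ be the number of vertices outside $V_0$ that are connected to $V_0$. Let $N_1\ge N_2$ be the numbers of vertices in the two largest components disjoint from $V_0$.

\begin{proposition}\label{prop:source}
Let $\rho\to0$ and $\rho K\to\infty$. Consider configuration models with at most $m$ half-edges, and sets $V_0$, such that
\[
\sum_{v\notin V_0}d_v\sim m,\quad\sum_{v\notin V_0}d_v^2=O(m),\quad\rho b_0^3=o(K^2),\quad\max_{[0,1]}\bar Z=O(K),\quad\bar Z(3\rho)\le-K.
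\]
Let $\sigma$ be the largest zero of $\bar Z$ in $[0,1]$. Then the largest of $N_0,N_1,N_2$ is $\sigma m+\op(\rho m)$, and the other two are $\op(\rho m)$.
\end{proposition}

\begin{proof}
We have $K\le-\bar Z(3\rho)\le3\rho m$, so $\rho m\to\infty$. By Lemma~\ref{lem:fluct} and~\eqref{eq:V}, uniformly for $s\le5\rho$,
\[
Z(s)=\bar Z(s)+\op(K),\qquad V(s)=sm+\op(\rho m).
\]
Fix $\delta\in(0,1)$. By~\eqref{eq:restarts} and Lemma~\ref{lem:convex} applied to $\bar Z$, the following hold whp: there is no restart in $(\delta\rho,\sigma-\delta\rho]$; there is a restart in $(s,s+\delta\rho]$ for every $s\in[\sigma,4\rho]$; and $J(3\rho)\ge K/3$.

The restarts cut time into periods. The first period discovers the $N_0$ vertices attached to $V_0$, and each later period discovers one component disjoint from $V_0$. Among the periods that begin by time $3\rho$, one has length within $3\delta\rho$ of $\sigma$, and all the others have length at most $3\delta\rho$.

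By~\eqref{eq:miss} and $\rho K\to\infty$, whp each of the two largest components disjoint from $V_0$ either has fewer than $\delta\rho m$ vertices or is met by one of the first $\lfloor K/3\rfloor$ restarts. So whp the largest of $N_0,N_1,N_2$ is within $4\delta\rho m$ of $\sigma m$, and the other two are at most $4\delta\rho m$.
\end{proof}

\subsection{The critical window}

\begin{proposition}\label{prop:critical}
If $b\to\infty$, $\rho b=O(1)$ and $Qm\ge-O(b^2)$, then $\sum_vd_v^2=O(m)$, and both $bL_1(\CMn)/m$ and its reciprocal are $\Op(1)$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:drift}(ii) gives $\sum_vd_v^2=O(m)$, and therefore $b=O(\sqrt m)$.

\emph{Upper bound.} Take $V_0=\emptyset$ and $s=x/b$, where $x\ge2$ is a constant so large that $s\ge2\rho$. The constants in this paragraph do not depend on $x$. By Lemma~\ref{lem:drift}(i) and (v), $-F(s)\ge K(s/2)\ge cb$. By Lemma~\ref{lem:drift}(iv) and~\eqref{eq:Kexp},
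\[
\operatorname{Var}Y(s)\le n_1s+s\sum_{d_v\ge3}d_v^3e^{-sd_v}=O(|F(s)|/s).
\]
So $Z(s)\le Y(s)\le F(s)/2$ with probability $1-O(1/x)$, and then $J(s)\ge cb/4$ by~\eqref{eq:restarts}. In this case the components met by the first $\lfloor cb/4\rfloor-1$ restarts have at most $V(s)$ vertices in total. By~\eqref{eq:miss}, the probability that a largest component has at least $sm$ vertices and is not among them is $O(e^{-cx/4})$. As $\bE V(s)\le sm$, we get $L_1\le x^2m/b$ with probability $1-O(1/x)$.

\emph{Lower bound.} Fix $\gamma>0$. We find $\delta>0$ and finitely many intervals of length $\delta/b$ in $[0,2/b]$ such that $Z>0$ on one of them with probability at least $1-2\gamma-o(1)$. There is no restart in that interval, so~\eqref{eq:V} then gives a component with at least $\delta m/(2b)$ vertices. By Lemma~\ref{lem:drift}(iii), $|F'|\le Cb^2$ on $[0,2/b]$ for some constant $C$. Passing to a subsequence, we have two cases.

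If $\Delta=\Omega(b)$, let $V_0$ consist of one vertex of degree $\Delta$. On $[0,\delta/b]$ we have $\bar Z=\Delta+O(\delta b)$, and Lemma~\ref{lem:fluct} gives $\bE\sup|Z-\bar Z|=O(\sqrt\delta\,b+1)$. So this interval works for small $\delta$.

If $\Delta=o(b)$, let $V_0=\emptyset$. The independent summands of $\tilde Y/b$ are uniformly $o(1)$, and for $0<x\le x'$,
\[
\operatorname{Cov}\bigl(Y(x/b),Y(x'/b)\bigr)=\sum_v(d_v-2)^2\beta_{d_v}(x/b)\bigl(1-\beta_{d_v}(x'/b)\bigr)\sim xb^2.
\]
By Lindeberg's theorem, the finite-dimensional distributions of $\tilde Y(x/b)/b$ converge to those of a Brownian motion $\mathcal W(x)$. Almost surely $\sup_{0<x\le1}(\mathcal W(x)-Cx)>0$. Hence there are $a>0$ and $x_1,\dots,x_k\in(0,1]$ such that
\[
\max_j\bigl(\tilde Y(x_j/b)/b-Cx_j\bigr)>3a
\]
with probability at least $1-\gamma-o(1)$. Choose $\delta\le1$ with $C\delta\le a$ and $16k\delta\le\gamma a^2$. By~\eqref{eq:maximal}, with probability at least $1-\gamma$, the process $\tilde Y$ stays within $ab$ of its initial value on each interval $[x_j/b,(x_j+\delta)/b]$. When both events hold, $Z\ge ab-2B(2/b)$ on one of these intervals. This suffices, as $\bE B(2/b)=O(1)$ by Lemma~\ref{lem:fluct}.
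\end{proof}

\subsection{The subcritical regime}

Here $Q<0$, and we use the notation
\[
\eps\coloneqq-Q,\qquad\theta\coloneqq\min\{\theta_0,1\},\qquad\omega\coloneqq\eps m\theta^2,\qquad\kappa\coloneqq\log(1/\varphi(\theta_0)).
\]
Thus $T=1+\log(2+\omega)/\kappa$. Note that $\eps\le n_1/m\le R$.

\begin{lemma}\label{lem:phi}
Suppose that $\eps m\ge b^2$.
\begin{enumerate}[(i)]
\item $1/(3b)\le\theta\le2\eps/R$.
\item $\eps\theta/6\le1-\varphi(\theta)\le1-\varphi(\theta_0)\le\eps\theta$.
\item If $\theta_0<\infty$, then $\varphi(4\theta_0)-1\ge\eps(1-e^{-4\theta_0})$.
\item If $\theta_0>4$, then $\kappa\ge\frac12\min\{\theta_0,\log(1/p)\}$, where $p\coloneqq2n_2/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta=d_v-2$, where $v$ is chosen with probability $d_v/m$. Then $-1\le\eta\le b$ and $\varphi(t)=\bE e^{t\eta}$. For $0\le t\le1$, the quantity $\varphi'(t)+\eps=\bE[\eta(e^{t\eta}-1)]$ lies between $tR/2$ and $tRe^{tb}$. Taking $t=\theta$ and $t=1/(3b)$ gives (i).

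The function $u(t)\coloneqq e^t\varphi'(t)=\bE[\eta e^{t(\eta+1)}]$ is convex and nondecreasing, with $u(0)=-\eps$ and $u(\theta)\le0$. So $u\ge-\eps$, and $u(t)\le-\eps(1-t/\theta)$ on $[0,\theta]$. Integrating $e^{-t}u(t)$ gives (ii).

For $k\ge0$, the inequality of arithmetic and geometric means gives
\[
e^{\lambda k}-1=(1-e^{-\lambda})(e^\lambda+\dots+e^{k\lambda})\ge(1-e^{-\lambda})ke^{\lambda(k+1)/2}.
\]
The outer terms are equal when $k=-1$. Hence $\varphi(\lambda)-1\ge(1-e^{-\lambda})u(\lambda/2)$. By convexity $u(2\theta_0)\ge\eps$, which gives (iii).

Part (iv) is clear if $\theta_0=\infty$, since then $\varphi(\theta_0)=p$. Otherwise $\varphi'(\theta_0)=0$ implies $\varphi(\theta_0)\le p+2(1-p)e^{-\theta_0}$. If $4e^{-\theta_0}\le p$, this is at most $p(1+(1-p)/2)\le\sqrt p$. If not, it is at most $6e^{-\theta_0}\le e^{-\theta_0/2}$.
\end{proof}

\begin{proposition}\label{prop:sub}
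If $Qm/b^2\to-\infty$, then both $L_1(\CMn)/T$ and its reciprocal are $\Op(1)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:phi}(i), $\omega\to\infty$, and so $\eps m\to\infty$. We work in discrete time and pass to subsequences freely. Let $m_t\in[m-2t-1,m]$ be the number of eligible half-edges at step $t+1$.

\emph{Upper bound.} Start from $V_0=\{v\}$, and let $\tau_v$ be the first $t$ with $X_t=0$. This is the number of edges in the component of $v$. Let $\lambda>0$ be such that
\[
\alpha\coloneqq\varphi(\lambda)+(1-e^{-\lambda})/m<1.
\]
For $t<\tau_v$, the sum of $d_w-2$ over the discovered vertices is at least $X_t-2\ge-1$. Also $d(e^{\lambda(d-2)}-1)\ge(d-2)(1-e^{-\lambda})$ for every integer $d\ge1$. Hence
\[
m_t\bigl(\bE[e^{\lambda(X_{t+1}-X_t)}\mid\cF_t]-1\bigr)\le\sum_{w\text{ undiscovered}}d_w(e^{\lambda(d_w-2)}-1)\le m(\alpha-1)\le m_t(\alpha-1).
\]
So $\alpha^{-t}e^{\lambda X_t}$ is a supermartingale up to $\tau_v$, and $\bE\alpha^{-\tau_v}\le e^{\lambda d_v}$. Since $e^x-1\le xe^x$ and $\varphi(\lambda)\le1$, for every integer $k\ge1$ we get
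\begin{equation}\label{eq:subUB}
\bP(L_1>k)\le\frac1k\sum_v\bP(\tau_v\ge k)\le\frac1k\sum_v\frac{e^{\lambda d_v}-1}{\alpha^{-k}-1}\le\frac{\lambda e^{2\lambda}m}{k(\alpha^{-k}-1)}.
\end{equation}

If $\kappa=O(1)$, take $\lambda=\theta$ and $k=\lceil14\log\omega/(\eps\theta)\rceil$. By Lemma~\ref{lem:phi}(ii), $\alpha\le1-\eps\theta/7$ for large $n$, and $\kappa=O(\eps\theta)$. So $k=O(T)$, and~\eqref{eq:subUB} is $O(1/\omega)$.

If $\kappa\to\infty$, then $\eps\theta\to1$ and $\omega\sim m$. Take $\lambda=\min\{\theta_0,\log m\}$ and $k=\lceil10\log m/\min\{\kappa,\log m\}\rceil=O(T)$. As $\varphi'(t)\ge-e^{-t}$, we have $\alpha\le e^{-\kappa}+2/m$. So $\alpha^{-k}\ge m^5$ for large $n$, and~\eqref{eq:subUB} is $o(1)$.

\emph{Lower bound.} We may assume that $T\to\infty$. By Lemma~\ref{lem:phi}(iv), it suffices to treat the two cases below. In the first we find a long path. In the second we show that $X$ reaches a high level, from which it takes a long time to descend.

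\emph{Case 1: $\kappa\ge\frac12\log(1/p)$.} Let $M\coloneqq m-2n_2\ge\omega$ and $k\coloneqq\lfloor\log M/(8\log(1/p))\rfloor$. Then $T=O(1+k)$, so $k\to\infty$. Since $1/p=1+M/(2n_2)$, this forces $n_2\ge M^{1-o(1)}$.

Take $V_0=\emptyset$. At any time, at most $M+2$ unpaired half-edges lie outside the undiscovered vertices of degree $2$. So each of the first $n_2/2$ steps discovers a vertex of degree $2$ with conditional probability at least $n_2/(n_2+M+2)\ge p^4$. A block of $k$ consecutive steps does so throughout with conditional probability at least $M^{-1/2}$, and it then discovers $k$ vertices of one component. The number of disjoint blocks is $\Omega(\min\{n_2,M\}/\log M)\ge M^{1-o(1)}$. Hence $L_1\ge k$ whp.

\emph{Case 2: $\theta_0\le4$, or $4<\theta_0<\infty$ and $\kappa\ge\theta_0/2$.} Put
\[
\lambda\coloneqq4\theta_0,\qquad\mu\coloneqq1-e^{-\lambda}\ge\theta/2,\qquad a\coloneqq\frac{\log\omega}{8\lambda},\qquad t_0\coloneqq\Bigl\lceil\frac{\sqrt\omega}{\eps\theta}\Bigr\rceil=o(m).
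\]
We have $\kappa\ge\eps\theta_0/24$, by Lemma~\ref{lem:phi}(ii) when $\theta_0\le4$. Hence $T=O(1+a/\eps)$. Moreover $a\theta\to\infty$. This is clear if $\theta_0\le4$, and otherwise it follows from $T=O(1+a)$.

If $\Delta\ge a$, let $V_0$ consist of one vertex of degree $\Delta$; otherwise let $V_0=\emptyset$. Let $\Psi_t$ be the sum of $d_v(d_v-2)$ over the vertices of degree at least $3$ discovered by step $t$. Then $X_t\le2+\Psi_t$ and $\Psi_0\le3b^2=o(\eps m)$. By Lemma~\ref{lem:phi}(i),
\[
\bE[\Psi_{2t_0}-\Psi_0]=O(t_0R)=O(\eps m/\sqrt\omega).
\]
So the first step $\zeta$ at which $\Psi_t-\Psi_0>\eps m\omega^{-1/4}$ exceeds $2t_0$ whp. For $t<\zeta$, both $\Psi_t$ and $X_t$ are $o(\eps m)$.

Let $\tau$ be the first $t$ with $X_t\ge a$. We claim that $\tau<t_0$ whp. If $\Delta\ge a$, then $\tau=0$. If $\Delta<a$, then $\Psi_0=0$, and $e^{\lambda k}-1\le\mu k\omega^{1/8}$ for integers $0\le k\le\Delta$. By Lemma~\ref{lem:phi}(iii), for $t<\tau'\coloneqq\min\{\tau,\zeta,t_0\}$,
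\[
m_t\bigl(\bE[e^{\lambda(X_{t+1}-X_t)}\mid\cF_t]-1\bigr)\ge m(\varphi(\lambda)-1)-\mu\omega^{1/8}\Psi_t-2\mu X_t\ge\mu\eps m/2.
\]
Thus $e^{\lambda X_t}$ has drift at least $\mu\eps/2$ before $\tau'$, while $e^{\lambda X_{\tau'}}\le e^{2\lambda a}=\omega^{1/4}$. It follows that $\bE\tau'\le2\omega^{1/4}/(\mu\eps)=o(t_0)$, which proves the claim.

Now follow the $\ell\coloneqq\lfloor a/(4\eps)\rfloor\le t_0$ steps after $\tau$, stopping if $X$ vanishes or $\zeta$ is reached. Each increment has conditional mean at least $-(\eps m+\Psi_t+2X_t)/m_t=-(1+o(1))\eps$, and conditional second moment at most $(Rm+4X_t)/m_t=O(R)$. Since $R\ell=O(a/\theta)=o(a^2)$, Doob's inequality shows that whp $X$ stays above $a/2$ during these steps. Each of them is a back step with conditional probability $o(1)$. So whp they discover at least $\ell/2=\Omega(T)$ vertices of one component.
\end{proof}

\section{Barely supercritical regime for the uniform model}\label{sec:UM}

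In Sections~\ref{sec:det}--\ref{sec:proofLLN} we assume that $\rho\to0$ and $\rho b\to\infty$. We first expose the edges at the vertices of degree much larger than $1/\rho$. There are so few of these edges that estimates with relative error $o(1)$ suffice, however close the sequence is to the window. The remaining degrees have bounded second moment, so Proposition~\ref{prop:source} applies. Theorem~\ref{thm:switch} then shows that what we have found is essentially one component.

\subsection{Deterministic properties of the sequence}\label{sec:det}

Write $K\coloneqq K(\rho)$. By~\eqref{eq:K} and Lemma~\ref{lem:drift}(ii) and (v), with absolute implied constants,
\begin{equation}\label{eq:scales}
\rho K\to\infty,\qquad\sum_{v:\,\rho d_v\ge1}d_v=O(K),\qquad K=O(\rho m).
\end{equation}
In particular $\rho\sqrt m\to\infty$, $\Delta=o(m)$, $d(U)=O(K)$ and $h\coloneqq d(U)/m=O(\rho)$. Since $F(\rho)=0$, Lemma~\ref{lem:drift}(i) gives
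\begin{equation}\label{eq:Fbounds}
(1-t/\rho)K(t)\le F(t)\le(1-t/\rho)K\qquad(0<t\le1).
\end{equation}

\begin{lemma}\label{lem:Fstar}
We have $F_*(0)\ge0$, $F_*''\le0\le F_*'''$ and $F_*(3\rho)\le-(2-o(1))K$. Moreover, $c\rho\le\rho_*\le(1+o(1))\rho$ for an absolute constant $c>0$. Finally, $\rho_*\sim\rho$ under either of the following conditions:
\begin{enumerate}[(a)]
\item $d(U)=o(\rho m)$, which holds in particular if $\sum_vd_v^2=O(m)$;
\item for every fixed $A\ge1$, the vertices with $1/A\le\rho d_v\le A$ have total degree $o(\rho m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_v$ be the product in~\eqref{eq:Fstar}. Then $e^{-hd_v}\le g_v\le(1+hd_v)^{-1}$, so
\[
0\le g_v-(1-h)^{d_v}\le(hd_v)^2.
\]
Hence $F_*(0)\ge d(U)-n_1h\ge0$. The signs of the derivatives can be checked term by term. With $t\coloneqq s+h-sh$,
\[
F(t)-F_*(s)=\sum_{v\notin U}(d_v-2)\bigl(g_v-(1-h)^{d_v}\bigr)(1-s)^{d_v}-\sum_{u\in U}\bigl(d_u-(d_u-2)\beta_{d_u}(t)\bigr).
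\]
The vertices of degree $1$ contribute between $-h\,d(U)$ and $0$. The last sum is nonnegative, and it is $o(K)$ if $t=\Omega(\rho)$, because $\rho\sqrt m\to\infty$. Therefore, for $t=\Omega(\rho)$,
\begin{equation}\label{eq:compare}
-o(K)\le F(t)-F_*(s)\le h^2\sum_{d_v\ge3}d_v^3e^{-sd_v}.
\end{equation}
The left inequality and~\eqref{eq:Fbounds} give the bound on $F_*(3\rho)$, so $s_*<3\rho$. Applied at $s=s_*$, they give $\rho_*\le(1+o(1))\rho$.

By~\eqref{eq:Kexp}, the right side of~\eqref{eq:compare} is $O(h^2K(s)/s^2)$. Suppose that $h\le c\rho$ with $c\le1/4$, and take $s=\rho/2$. Then~\eqref{eq:Fbounds} gives $F_*(s)\ge(1/4-O(c^2))K(s)>0$ for small $c$. So either $h>c\rho$ or $s_*\ge\rho/2$, and in both cases $\rho_*\ge c\rho$.

For the last statement, we check that the right side of~\eqref{eq:compare} is $o(K)$ when $s\asymp\rho$. Under (a) this is clear; note also that $d(U)\le\sum_vd_v^2/\sqrt m$. Under (b), the terms with $\rho d_v<1/A$ add up to at most $7h^2m/(A\rho)=O(K/A)$, by Lemma~\ref{lem:drift}(ii). Those with $\rho d_v>A$ add up to $O(K/A)$, by~\eqref{eq:scales}. The others add up to $o(h^2m/\rho)=o(K)$, and $A$ is arbitrary.

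Now fix a small $\delta>0$. If $h\le(1-2\delta)\rho$, choose $s\asymp\rho$ with $t=(1-\delta)\rho$. Then $F_*(s)\ge\delta K(t)-o(K)>0$. So in all cases $\rho_*\ge(1-2\delta)\rho$.
\end{proof}

\subsection{Exposing the neighbours of the hubs}

Fix a constant $A\ge1$, on which implied constants may now depend. Let
\[
H\coloneqq\{u:d_u>A/\rho\},\qquad S\coloneqq[n]\setminus H,\qquad h_H\coloneqq d(H)/m.
\]
For large $n$ we have $U\subseteq H$. By~\eqref{eq:scales} and Lemma~\ref{lem:drift}(ii), there is an absolute constant $C_0$ such that
\begin{equation}\label{eq:HS}
d(H)\le C_0K=o(m),\qquad\sum_{v\in S}d_v^2\le7Am.
\end{equation}
Let $\Gamma$ be the set of vertices of $S$ that have a neighbour in $H$ in the graph $\Gn$. For $v\in S$ put
\[
q_v\coloneqq1-\prod_{u\in H}\frac{m}{m+d_ud_v},\qquad\text{so that}\qquad h_Hd_v-(h_Hd_v)^2\le q_v\le h_Hd_v.
\]
We write $N(x)$ for the neighbourhood of $x$, and $N[x]\coloneqq N(x)\cup\{x\}$.

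\begin{lemma}\label{lem:edge}
Uniformly over distinct $v,w\in S$ and over the possible values of $N(w)\cap H$,
\[
\bP\bigl(v\in\Gamma\mid N(w)\cap H\bigr)=(1+o(1))q_v.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:HS} and the Cauchy--Schwarz inequality, in any graph with degree sequence $\bfd_n$ every vertex $x$ satisfies
\begin{equation}\label{eq:nbhd}
d(N[x])\le d(H)+\sqrt{7Am(\Delta+1)}=o(m).
\end{equation}
Fix $u\in H$ and $H'\subseteq H\setminus\{u\}$. Consider the graphs with the given value of $N(w)\cap H$ in which $v$ has no neighbour in $H'$. Let $\cB$ consist of those that contain the edge $uv$, and $\cA$ of the others. Let $\cP$ be the set of pairs whose status has been prescribed, namely the pairs from $w$ to $H$ and from $v$ to $H'$.

A switching from $\cA$ to $\cB$ is given by a tuple $(u',v',x,y)$. It replaces three edges $uu'$, $vv'$, $xy$ by three non-edges $uv$, $u'x$, $v'y$. We require these to be six different pairs of distinct vertices, none of them in $\cP$.

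A graph in $\cA$ admits at most $d_ud_vm$ switchings. We get a valid one from any $u'\in N(u)\setminus\{w\}$, any $v'\in N(v)$, and any oriented edge $(x,y)$ with no end in $H\cup\{v,w\}\cup N[u']\cup N[v']$. By~\eqref{eq:nbhd} and $d_u>1/\rho\to\infty$, the number of switchings is $(1-o(1))d_ud_vm$.

A graph in $\cB$ admits at most $m^2$ inverse switchings. Let $I\coloneqq H\cup\{w\}\cup N[u]\cup N[v]$. We get a valid one from any oriented edge $(u',x)$ with no end in $I$, together with any oriented edge $(v',y)$ with no end in $I\cup N[x]$. So their number is $(1-o(1))m^2$.

Thus $|\cB|=(1+o(1))|\cA|d_ud_v/m$, uniformly. Revealing the pairs from $v$ to $H$ one at a time gives
\[
\bP\bigl(v\notin\Gamma\mid N(w)\cap H\bigr)=\prod_{u\in H}\Bigl(1+(1+o(1))\frac{d_ud_v}m\Bigr)^{-1}=(1-q_v)^{1+o(1)}=1-(1+o(1))q_v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Gamma}
For any deterministic numbers $c_v$ with $|c_v|\le d_v$,
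\[
\sum_{v\in\Gamma}c_v=\sum_{v\in S}c_vq_v+\op(K).
\]
In particular, $|\Gamma|=d(H)+\op(K)$, and $d(\Gamma)=O(K)$ whp.
\end{lemma}

\begin{proof}
By~\eqref{eq:HS}, $\sum_{v\in S}d_vq_v\le7A\,d(H)=O(K)$. By Lemma~\ref{lem:edge},
\[
\bE\Bigl(\sum_{v\in S}c_v(\ind{v\in\Gamma}-q_v)\Bigr)^2=O\Bigl(\sum_{v\in S}d_v^2q_v\Bigr)+o(K^2)=O(K/\rho)+o(K^2)=o(K^2).
\]
For the last statements take $c_v=d_v$ and $c_v=1$, and note that $\sum_{v\in S}q_v=h_Hd(S)+O(h_H^2m)=d(H)+o(K)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:LLN}}\label{sec:proofLLN}

The bounds on $\rho_*$ are in Lemma~\ref{lem:Fstar}. Fix $\delta\in(0,1/2)$, and choose $A\ge9/\delta^3$ such that $C_0e^{-\delta A}\le\delta^2/20$.

Condition on all the edges that meet $H$. The graph $\Gn[S]$ is then uniform among the simple graphs with the residual degrees, and these equal $d_v$ for $v\in S\setminus\Gamma$. Consider the configuration model with the residual degrees, explored from $V_0=\Gamma$, and let $\bar Z$ be its drift function.

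The number of edges between $H$ and $S$ lies between $|\Gamma|$ and $d(H)$. So Lemma~\ref{lem:Gamma} gives
\[
X_0=d(H)+\sum_{v\in\Gamma}(d_v-2)+\op(K).
\]
Applying the lemma again with $c_v=(d_v-2)(1-s)^{d_v}$, we obtain, for each deterministic $s\le5\rho$,
\begin{equation}\label{eq:Zbar}
\bar Z(s)=d(H)+\sum_{v\in S}(d_v-2)\bigl(1-(1-q_v)(1-s)^{d_v}\bigr)+\op(K).
\end{equation}

We compare this with $F_*(s+h')$, where $h'\coloneqq h_H-h$. If $u\in H\setminus U$ and $v\in S$, then $d_ud_v/m\le A/(\rho\sqrt m)=o(1)$. Comparing logarithms gives, uniformly in $v\in S$,
\[
(1-s)^{d_v}\prod_{u\in H\setminus U}\frac m{m+d_ud_v}=(1-s-h')^{d_v}+o(h'd_v).
\]
By~\eqref{eq:HS}, the sums over $S$ in~\eqref{eq:Zbar} and in $F_*(s+h')$ therefore differ by $o(h'm)=o(K)$. If $s+h'\ge\delta\rho$, the term of a vertex $u\in H\setminus U$ in $F_*(s+h')$ differs from $d_u$ by at most $2+d_ue^{-\delta A}$. Also $|H|\le\rho\,d(H)=o(K)$. Hence, for each deterministic $s\in[0,5\rho]$ with $s+h'\ge\delta\rho$, whp
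\begin{equation}\label{eq:approx}
|\bar Z(s)-F_*(s+h')|\le\delta^2K/10.
\end{equation}

We can now check that the hypotheses of Proposition~\ref{prop:source} hold whp. The first two follow from~\eqref{eq:HS} and Lemma~\ref{lem:Gamma}. By Lemma~\ref{lem:drift}(iv) and~\eqref{eq:K},
\[
\rho b_0^3\le n_1\rho+\rho\sum_{v\in S:\,d_v\ge3}d_v^3=O(K/\rho)=o(K^2).
\]
By~\eqref{eq:Fbounds}, $\max\bar Z\le d(\Gamma)+|\Gamma|+\max F=O(K)$. Finally, $\bar Z(3\rho)\le-K$ by~\eqref{eq:approx} and Lemma~\ref{lem:Fstar}.

Let $\sigma$ be the largest zero of $\bar Z$. We claim that whp
\begin{equation}\label{eq:sigma}
|\sigma+h'-s_*|\le2\delta\rho.
\end{equation}
Apply Lemma~\ref{lem:convex} to $F_*$. At $s=\max\{0,s_*+\delta\rho-h'\}$, the bound~\eqref{eq:approx} gives $\bar Z(s)<0$. So $s>\sigma\ge0$, which means that $\sigma+h'<s_*+\delta\rho$. If $s_*-\delta\rho\ge\max\{h',\delta\rho\}$, then~\eqref{eq:approx} gives $\bar Z(s_*-\delta\rho-h')>0$, so $\sigma+h'\ge s_*-\delta\rho$. Otherwise $\sigma+h'\ge h'\ge s_*-2\delta\rho$. This proves~\eqref{eq:sigma}.

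The residual degrees have sum $(1-o(1))m$ and sum of squares at most $7Am$. By Theorem~\ref{thm:simple}, the conclusion of Proposition~\ref{prop:source} holds for $\Gn[S]$. It holds uniformly over the outcomes of the conditioning that satisfy the bounds above, since we may apply it to a worst outcome for each $n$.

Let $W$ be the union of the components of $\Gn$ that meet $H$. Then $|W|=|H|+|\Gamma|+N_0$, and the two largest components outside $W$ have $N_1$ and $N_2$ vertices. We have $|W|+N_1=(h+h'+\sigma)m+\op(\rho m)$. By~\eqref{eq:sigma}, whp
\begin{equation}\label{eq:total}
\bigl||W|+N_1-\rho_*m\bigr|\le3\delta\rho m,\qquad N_2\le\delta\rho m.
\end{equation}

It remains to show that this mass lies in one component. Apply Theorem~\ref{thm:switch} with $D=\lfloor A/\rho\rfloor$. By Markov's inequality, with probability at least $1-\delta$,
\begin{equation}\label{eq:glue}
\sum_{\cC\subseteq W}\min\{|\cC|,L_2^2/|\cC|\}\le\delta^2\rho m.
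\end{equation}
Assume~\eqref{eq:total} and~\eqref{eq:glue}, and let $\cC_1$ be a largest component. Then $|W\setminus\cC_1|\le\delta^2\rho m$. If $\cC_1\not\subseteq W$, then $L_1=N_1$, $|W|\le\delta^2\rho m$ and $L_2\le\delta\rho m$. If $\cC_1\subseteq W$, then $L_1\le|W|\le4\rho m$, and~\eqref{eq:glue} gives $N_1\le L_2\le2\delta\rho m$. In both cases
\[
|L_1-\rho_*m|\le6\delta\rho m\qquad\text{and}\qquad L_2\le2\delta\rho m.
\]
Since $\delta$ is arbitrary and $\rho_*\ge c\rho$, the theorem follows.\qed

\subsection{Proof of Theorem~\ref{thm:order}}\label{sec:prooforder}

We now drop the standing assumptions of this section. For the linear scale we use the following result. Let $M\coloneqq m-2n_2$, let $j$ be the least index with $\sum_{i\le j}d_i(d_i-2)>0$ (or $j=n$ if there is none), and let $M_+\coloneqq\sum_{i\ge j}d_i$.

\begin{theorem}[{Joos, Perarnau, Rautenbach and Reed~\cite[Theorem~2]{JPRR}}]\label{thm:JPRR}
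For every $c>0$ there is $\gamma>0$ such that, if $M\to\infty$ and $M_+\ge cM$, then $L_1(\Gn)\ge\gamma n$ whp.
\end{theorem}

For each $n$ there are finitely many graphical sequences, and $0<\Lambda<\infty$ for each of them. So it is enough to show that every family of degree sequences with $n\to\infty$ has a subsequence along which $L_1(\Gn)/\Lambda$ and its reciprocal are $\Op(1)$.

If $Qm/b^2\to-\infty$, this follows from Proposition~\ref{prop:sub} and Theorem~\ref{thm:simple}. We may therefore assume that $Qm\ge-O(b^2)$. Then
\[
\Lambda\asymp\rho n+n/(1+b).
\]
This is the definition if $Qm\ge-b^2$. Otherwise $\rho=0$, and Lemma~\ref{lem:phi} gives $\theta\asymp1/b$, $\omega\asymp1$ and $\kappa\asymp b/m$, so that $T\asymp m/b\asymp n/(1+b)$. Note also that $M\le b^3\le M^3$. Along a further subsequence, one of four cases occurs.

\emph{Case 1: $b=O(1)$.} Then $\Lambda\asymp n$, $M=O(1)$ and $m\sim2n$. Explore $\CMn$ from a vertex of degree $2$. As long as every step has discovered a vertex of degree $2$, step $t+1$ fails to do so with probability at most $(M+1)/(m-2t-1)$. So $L_1(\CMn)\ge\delta n$ with probability $1-O(\delta)$, and Theorem~\ref{thm:simple} applies.

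\emph{Case 2: $b\to\infty$ and $\rho b=O(1)$.} Then $\Lambda\asymp m/b$. Use Proposition~\ref{prop:critical} and Theorem~\ref{thm:simple}.

\emph{Case 3: $\rho b\to\infty$ and $\rho\to0$.} Then $\Lambda\asymp\rho m$. Use Theorem~\ref{thm:LLN}.

\emph{Case 4: $b\to\infty$ and $\rho$ is bounded away from $0$.} Then $\Lambda\asymp n$ and $M\to\infty$. By the choice of $j$, the sum of $d_i(d_i-2)$ over the indices $i<j$ with $d_i\ge3$ is at most $n_1$. For $d\ge2$ we have $\beta_d(\rho)/d\le\beta_2(\rho)/2=\rho(1-\rho/2)$. Hence
\[
0\le F(\rho)\le-n_1\rho+n_1\rho(1-\rho/2)+M_+,
\]
that is, $n_1\le2M_+/\rho^2$. It follows that $M\le2n_1+M_+=O(M_+)$, and Theorem~\ref{thm:JPRR} completes the proof.\qed

\section{The second largest component}\label{sec:second}

Once the edges that lie on cycles have been exposed, the rest of $\Gn$ is a uniform forest with prescribed degrees, and simplicity imposes no further constraint. We use this observation to prove Theorem~\ref{thm:second}.

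\subsection{Subtrees of a uniform tree}

\begin{lemma}\label{lem:fringe}
Consider a uniformly random labelled tree with prescribed degrees, with $\ell\ge2$ leaves and no node of degree $2$. Root it at a fixed leaf. For $k\ge1$, the expected number of edges with at least $k$ leaves below them is at most $10\ell/\sqrt k$.
\end{lemma}

\begin{proof}
There are at most $2\ell$ nodes other than the root, one below each edge. Order the children of each node uniformly at random. List the non-root nodes in depth-first order, and rotate the list so that it starts at a uniformly random node. By the cycle lemma, the result is a uniformly random ordering $v_1,v_2,\dots$ of these nodes. The subtree of $v_1$ has $\tau$ nodes, where $\tau$ is the first zero of $S_t\coloneqq1+\sum_{i\le t}(\deg(v_i)-2)$. It suffices to prove that $\bP(\tau\ge k)\le5/\sqrt k$.

While $S_t>0$, the remaining increments add up to $-S_t<0$ and none of them is zero. So $S$ is a supermartingale up to $\tau$, and each increment equals $-1$ with conditional probability at least $1/2$. Let $\tau'$ be the exit time of $S$ from $(0,\sqrt k]$. Define $f(x)\coloneqq x(2\sqrt k-x)$ for $x\le\sqrt k$, and $f(x)\coloneqq k$ for $x>\sqrt k$. This function is concave and nondecreasing, and for $t<\tau'$,
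\[
f(S_{t+1})\le f(S_t)+f'(S_t)(S_{t+1}-S_t)-\ind{S_{t+1}=S_t-1}.
\]
Hence $f(S_t)$ has drift at most $-1/2$, and $\bE\tau'\le2f(1)\le4\sqrt k$. Therefore $\bP(\tau\ge k)\le\bP(\tau'\ge k)+\bP(S_{\tau'}>\sqrt k)\le5/\sqrt k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}

Let $E_0$ be the set of edges of $\Gn$ that lie on a cycle; the other edges are bridges. Call the components of $([n],E_0)$ \emph{nodes}. The bridges form a forest on the nodes, whose degrees are determined by $E_0$. Given $E_0$, every forest with these degrees arises from the same number of graphs, namely the number of ways of assigning the ends of its edges to vertices. So the forest is uniform.

Delete the isolated nodes and suppress the nodes of degree $2$, to obtain the \emph{reduced forest}. Given $E_0$, it is again uniform with prescribed degrees. Say that it has $\ell$ leaves and $e$ edges. These numbers are determined by $E_0$, and they satisfy $\ell\ge n_1$ and $\ell/2\le e\le2\ell$.

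Given the reduced forest, the numbers of suppressed nodes on its edges form a uniform weak composition of some $q\le n-e$ into $e$ parts. The sum of $j$ parts is beta-binomial, with mean $qj/e$ and variance $q\frac je(1-\frac je)\frac{q+e}{e+1}$. So the number of bridges represented by $j$ given edges has
\begin{equation}\label{eq:composition}
\text{mean at most }jn/e\qquad\text{and variance at most }j(n/e)^2.
\end{equation}

Let $\cT_*$ be the tree of the reduced forest with the most leaves. Ties are broken in favour of the tree whose leaves contain the smallest vertex. Let $\ell_*\ge2$ be its number of leaves, and let $\cC_*$ be the corresponding component of $\Gn$. Given $E_0$ and the partition of the nodes into trees, $\cT_*$ is a uniform tree, so Lemma~\ref{lem:fringe} applies to it. Let $x\ge3$ and $k\coloneqq\lceil x\ell^{2/3}\rceil$. We bound all the components other than $\cC_*$ in three steps.

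\emph{Step 1: leaves.} Condition on $E_0$. Let $\Phi$ be the total number of leaves in those trees other than $\cT_*$ that have at least $k$ leaves. Choose distinct leaves $r,y$ of $\cT_*$, and one of the $\Phi$ leaves, say $w$. Let $v$ and $u$ be the neighbours of $y$ and $w$. Replace $vy,uw$ by $vu,yw$.

The result is a forest with the same degrees. In it, the tree containing $r$ has $\ell_*'\in(\ell_*,2\ell_*]$ leaves, so it is the distinguished tree. Seen from $r$, the edge $vu$ has at least $k-1$ leaves below it. The old forest is determined by the new one together with $r$, this edge, and the leaf $y$.

Give each switching the weight $\ell_*^{-2}\le4(\ell_*')^{-2}$. The total weight leaving a forest is at least $\Phi/2$. In the new forest there are at most $\ell$ choices for $y$, so Lemma~\ref{lem:fringe} gives $\bE[\Phi\mid E_0]\le80\ell/\sqrt{k-1}$. If $\Phi>0$, then $\Phi\ge k$. Hence, with probability $1-O(x^{-3/2})$, every tree other than $\cT_*$ has fewer than $k$ leaves, and so at most $2k$ edges.

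\emph{Step 2: bridges.} By~\eqref{eq:composition} and Chebyshev's inequality, a tree with $j\le2k$ edges represents more than $4kn/e$ bridges with probability at most $j/(4k^2)$. The sum of these bounds over all trees is at most $e/(4k^2)\le x^{-2}$. So, with probability $1-O(x^{-3/2})$, every component other than $\cC_*$ has at most $4kn/e\le16xn/n_1^{1/3}$ bridges.

\emph{Step 3: edges on cycles.} We now switch in the graph itself, without conditioning. Let $\Phi'$ be the number of edges of $E_0$ outside $\cC_*$. Choose one of them with an orientation, say $(u,w)$, and choose distinct leaves $r,r'$ of $\cT_*$. Let $vy$ be the bridge at the node $r'$, with $y\in r'$. Replace $vy,uw$ by $vu,yw$. The new graph is simple and has the same degrees. The two components have merged, and $vu$ and $yw$ are bridges separating $r$ from $r'$.

The only node that changes is the one containing $uw$. It becomes a path of one or more nodes between the two new bridges, and none of these is a leaf. So the merged component keeps all the leaves of $\cT_*$ and has at most $2\ell_*$ leaves. In particular it is the distinguished component of the new graph. The old graph is determined by the new one together with $r$, $r'$ and the bridge $vu$. Using the weight $\ell_*^{-2}$ again, we obtain
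\[
\bE\Phi'\le4\,\bE\Bigl[\ell_*^{-2}\sum_{r,r'}\#\{\text{bridges separating $r$ from $r'$}\}\Bigr],
\]
where $r,r'$ range over the leaves of $\cT_*$. By Lemma~\ref{lem:fringe}, the sum of the distances in $\cT_*$ from $r$ to the other leaves has conditional mean at most $\sum_{i\le\ell_*}10\ell_*/\sqrt i\le20\ell_*^{3/2}$. By~\eqref{eq:composition}, each edge represents at most $2n/\ell$ bridges on average. Therefore $\bE\Phi'\le160n/\sqrt{n_1}$, and $\Phi'\le xn/n_1^{1/3}$ with probability at least $1-160/x$.

Combining Steps 2 and 3, with probability $1-O(1/x)$ every component other than $\cC_*$ has at most $18xn/n_1^{1/3}$ vertices. Rescaling $x$ proves the theorem.\qed

\section{Proofs of Corollary~\ref{cor:field} and Proposition~\ref{prop:example}}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
Fix $x>0$. Uniformly in $v$, we have $\beta_{d_v}(x\sigma)=1-o(1)$ for $v\in S_0$, and $\beta_{d_v}(x\sigma)=d_vx\sigma-(1+o(1))\binom{d_v}2x^2\sigma^2$ for $v\notin S_0$. Using the equation for $\sigma$,
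\begin{align*}
F(x\sigma)&=(1+o(1))m_0+xQ_0\sigma m-(1+o(1))x^2R_0\sigma^2m/2\\
&=(1-x+o(1))\bigl(m_0+xR_0\sigma^2m/2\bigr).
\end{align*}
Hence $\rho\sim\sigma\to0$, and $\rho b\ge\rho(\Delta-2)\to\infty$. Condition (b) of Lemma~\ref{lem:Fstar} holds, so $\rho_*\sim\sigma$. Now apply Theorem~\ref{thm:LLN}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
Let $k\to\infty$ through the even integers. Take one vertex of degree $k^3$, $k^2$ vertices of degree $k$, and $k^4-2k^3$ vertices of degree $1$. This sequence is realised by a union of stars, and $m=k^4\sim n$. The set $U$ consists of the vertex of degree $k^3$. For fixed $z>0$,
\[
k^{-3}F(z/k)\to2-e^{-z}-z,\qquad k^{-3}F_*(z/k)\to1+\bigl(1-\tfrac12e^{-z}\bigr)-(1+z).
\]
So $\rho\sim y/k$, $\rho b\to\infty$ and $\rho_*\sim(1+x)/k$. Theorem~\ref{thm:LLN} gives the statement for $\Gn$.

For $\CMn$, apply Proposition~\ref{prop:source} with $V_0=U$ and $K=K(\rho)\asymp k^3$. We have $\sum_{v\notin V_0}d_v\sim m$, $\sum_{v\notin V_0}d_v^2\le2m$, $\rho b_0^3=O(k^4)$ and $\max\bar Z\le2k^3$. Moreover $\bar Z(s)=F(s)+O(1)$ for $s\asymp1/k$. Hence $\bar Z(3\rho)\le-K$ by~\eqref{eq:Fbounds}, and $\sigma\sim y/k$. We conclude that $L_1(\CMn)=(y+\op(1))k^3$.
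\end{proof}

\end{document}
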